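\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\cl}{{\rm cl}}

\begin{document}

\title{The superrigidity of fundamental groups of random 2-dimensional complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the fundamental group of a Linial--Meshulam random 2-complex with
$$n^{-1+\epsilon}\le p\le n^{-3/5-\epsilon}.$$
We show that, with probability tending to one, every measurable cocycle with values in $G$, over every ergodic probability measure preserving action of $G$, is cohomologous either to the trivial homomorphism or to the identity. No integrability is assumed. It follows that every nontrivial endomorphism of $G$ is an inner automorphism, and that the hyperbolic group $G$ is superrigid for measure equivalence: any countable group measure equivalent to $G$ maps, with finite kernel, onto a subgroup of finite index in $G$. Moreover, every free weakly mixing action of $G$ is determined by its von Neumann algebra. The groups of two independent random complexes admit no nontrivial homomorphism between them and are not measure equivalent.
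\end{abstract}

\section{Introduction}

Linial and Meshulam \cite{LM} introduced a two-dimensional counterpart of the Erd\H{o}s--R\'enyi graph. One starts from the complete graph on $n$ vertices and fills each triangle independently with probability $p$. The fundamental group of the resulting complex $Y$ is now one of the standard models of a random group.

For $p\ll n^{-1}$ this group is free \cite{CCFK}. Babson, Hoffman and Kahle \cite{BHK} proved that it is nontrivial and hyperbolic for $p\le n^{-1/2-\epsilon}$, and trivial for $p\ge n^{-1/2+\epsilon}$. Costa and Farber \cite{CF1} showed that for $p\ll n^{-46/47}$ the complex becomes aspherical once a face is removed from each tetrahedron, and that the group has cohomological dimension two if in addition $p>c/n$ with $c>3$. In \cite{CF2} they extended the statement on dimension to $p\ll n^{-3/5}$, beyond which 2-torsion appears. Hoffman, Kahle and Paquette \cite{HKP} established property (T) for $p\ge(2+\epsilon)\log n/n$.

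These results describe features that nearly all samples share. They do not say whether two samples give different groups, which symmetries these groups have, or which other groups resemble them. Such classification questions have accompanied random groups from the start, see \cite{Gr}, \cite[Part IV]{Ol}. For generic one-relator groups, rigidity up to isomorphism was proved by Kapovich, Schupp and Shpilrain \cite{KSS}.

In this paper we prove rigidity up to a much coarser relation, Gromov's \emph{measure equivalence} \cite{Gr}. A group is called \emph{superrigid} for this relation if every countable group measure equivalent to it is isomorphic to it up to finite kernels and finite index. Following Furman's work on higher rank lattices \cite{Fu}, superrigidity was proved for mapping class groups by Kida \cite{Ki}, for ${\rm Out}(F_N)$ by Guirardel and Horbez \cite{GH}, and for Higman groups by Horbez and Huang \cite{HH}. Among hyperbolic groups, free groups and surface groups are very flexible. Cocompact lattices in $SO(k,1)$, $k\ge3$, are measure equivalent to all other lattices of the same Lie group, and Bader, Furman and Sauer \cite{BFS} proved the converse under an integrability assumption. We know of no earlier example of an infinite hyperbolic group that is superrigid. Theorem \ref{thm2} shows that the fundamental group of a random 2-complex is such an example, throughout the range of exponents in which it has cohomological dimension two.

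The proof treats a cocycle as a random map of the universal cover $\tilde Y$ to itself. We first modify this map so that most edges have short images (Theorem \ref{short}). This step combines the local correction of Kaufman, Kazhdan and Lubotzky \cite{KKL} with the harmonic map method of Wang \cite{Wa} and Izeki and Nayatani \cite{IN}. We then classify short maps on the link of a vertex (Theorem \ref{local}): the image of a typical link edge passes through one of a few points, or runs along one of a few translates of the link itself. Here we use Hrushovski's closure operation \cite{Hr} and a deletion argument in the spirit of \cite{JR}. Maps from expanders to spaces built from random graphs were studied, with other aims, by Mendel and Naor \cite{MN}. Finally, the spectral method of Garland \cite{Ga} and \.Zuk \cite{Zu} turns these local lists into one global point or one global translation.

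\section{The main results}

We write $Y(n,p)$ for the Linial--Meshulam model on the vertex set $[n]=\{1,\dots,n\}$, and call 2-simplexes \emph{faces}. A statement holds a.a.s.\ if its probability tends to one as $n\to\infty$. All measure spaces are standard, and identities between measurable maps hold almost everywhere. We abbreviate ``probability measure preserving'' to p.m.p.

\begin{definition}{\rm
Let $G,G'$ be countable groups and let $G$ act on a probability space $\Omega$, preserving the measure. A \emph{cocycle} is a measurable map $c:G\times\Omega\to G'$ with $c(gh,\omega)=c(g,h\omega)c(h,\omega)$. It is \emph{cohomologous} to a homomorphism $\tau:G\to G'$ if
$$c(g,\omega)=b(g\omega)\,\tau(g)\,b(\omega)^{-1}$$
for some measurable $b:\Omega\to G'$.

A \emph{coupling} of countable groups $G$ and $\Gamma$ is a $\sigma$-finite measure space with commuting free measure preserving actions of $G$ and $\Gamma$, each having a fundamental domain of finite positive measure. The groups are \emph{measure equivalent} if they have a coupling.}
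\end{definition}

Fix $0<\epsilon\le1/5$. Throughout the paper we assume that
\begin{equation}\label{range}
n^{-1+\epsilon}\le p,\,p'\le n^{-3/5-\epsilon}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm1}
Let $Y\in Y(n,p)$ and $G=\pi_1(Y)$. A.a.s.\ the following hold simultaneously for all ergodic p.m.p.\ actions of $G$ on a space $\Omega$.

(A) Every cocycle $G\times\Omega\to G$ is cohomologous to the trivial homomorphism or to the identity.

(B) If $Y'\in Y(n,p')$ is independent of $Y$, then every cocycle $G\times\Omega\to\pi_1(Y')$ is cohomologous to the trivial homomorphism.
\end{theorem}

\begin{theorem}\label{thm2}
In the same notation, a.a.s.\ the following hold.

(A) Every nontrivial homomorphism from a subgroup of finite index in $G$ to $G$ is the restriction of an inner automorphism. In particular ${\rm Out}(G)=1$.

(B) Every countable group $\Gamma$ measure equivalent to $G$ admits a homomorphism to $G$ with finite kernel and with image of finite index.

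(C) Let $G$ act on $\Omega$ by a free weakly mixing p.m.p.\ action, and let any countable group $\Gamma$ act on $\Omega'$ by a free ergodic p.m.p.\ action. If the actions are orbit equivalent, or if $L^\infty(\Omega)\rtimes G\cong L^\infty(\Omega')\rtimes\Gamma$, then $\Gamma\cong G$ and the actions are conjugate.

(D) There is no nontrivial homomorphism $G\to\pi_1(Y')$, and the two groups are not measure equivalent.
\end{theorem}

Theorem \ref{thm2} is deduced from Theorem \ref{thm1} in \S\ref{last}.

The exponent $-1$ in (\ref{range}) cannot be lowered. For $p\le\log n/n$ some edge lies in no face, so $G$ has a free factor $\Z$ and Theorem \ref{thm2}(A) fails. The exponent $-3/5$ is used for torsion freeness and in Lemma \ref{edges}. We do not treat the range between $n^{-3/5}$ and $n^{-1/2}$, and we prove nothing about quasi-isometries.

\section{A reduction of Theorem \ref{thm1}}

In this section we deduce Theorem \ref{thm1} from Theorems \ref{short} and \ref{local}, which are proved later. To treat (A) and (B) together, we let $Y'$ denote either $Y$ itself or an independent complex, and put $G'=\pi_1(Y')$. The number $n$ is always large, and implicit constants depend only on $\epsilon$.

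We use the following known results.

\begin{theorem}\label{known}
There is an absolute constant $C_0$ such that, under (\ref{range}), a.a.s.:

(A) {\rm\cite{BHK}, \cite{CF2}} The group $\pi_1(Y)$ is nontrivial and torsion free. In every subcomplex of $Y$, a null-homotopic edge loop of length $l$ bounds a van Kampen diagram with at most $C_0l$ faces.

(B) {\rm\cite{HKP}} In the link of every vertex of $Y$ there are no isolated vertices, and the random walk operator has norm at most $\lambda=n^{-\epsilon/3}$ on functions of mean zero.
\end{theorem}

Part (A) consists of Theorem A and the uniform hyperbolicity theorem of \cite{CF2}, together with nontriviality from \cite{BHK}. Part (B) is a weak form of the spectral gap theorem of \cite{HKP}, applied to the links, which are binomial random graphs. By Chernoff's bound we may also assume that every link has at least $0.4pn^2$ edges.

Let $V$ and $V'$ be the vertex sets of the universal covers $\tilde Y$ and $\tilde Y'$. The groups $G$ and $G'$ act freely on them. The \emph{label} of a vertex is its image in $[n]$. Let $d$ be the edge path metric on $V'$, and let $(a|b)_o=\frac12(d(o,a)+d(o,b)-d(a,b))$. By Theorem \ref{known}(A) and \cite[III.H.2.9]{BH} there is an absolute integer $\delta\ge1$ such that
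\begin{equation}\label{chain}
(a_0|a_k)_o\ge\min_i\,(a_i|a_{i+1})_o-\delta\lceil\log_2k\rceil
\end{equation}
for all $o,a_0,\dots,a_k\in V'$. The group $G$ is torsion free and hyperbolic, and it is not cyclic because $H_1(Y;\Z/2)=0$ by \cite{LM}. Hence all its nontrivial conjugacy classes are infinite.

For $x\in V$ let $L_x$ be the link of $x$, let $\pi_x$ be the stationary distribution on $L_x$, and let $A_x$ be its random walk operator.

Let $(x,y,z)$ be an ordered face of $\tilde Y$, drawn uniformly from a set of representatives of the $G$-orbits. When $G$ acts on $\Omega$, we also draw an independent point $\omega\in\Omega$. The symbols $\E$ and $\P$ in this section and in \S\ref{prfshort} refer to this choice, and are applied only to $G$-invariant quantities. Such expectations do not depend on the representatives and are symmetric in $x,y,z$. Given $x$, the pair $(y,z)$ may be taken to be a uniformly random oriented edge of $L_x$.

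\begin{lemma}[\cite{Ga}, \cite{Zu}]\label{garland}
Let $\mathcal H$ be a unitary representation of $G$. On the space of equivariant maps $\xi:V\to\mathcal H$, with $\|\xi\|^2=\E\|\xi_x\|^2$, put $(A\xi)_x=\sum_y\pi_x(y)\xi_y$. The fixed vectors of $A$ are the constant maps with $G$-invariant value. On their orthogonal complement, $\|A\|\le2\lambda$.
\end{lemma}

\begin{proof}
The operator $A$ is self-adjoint and $\langle A\xi,\xi\rangle=\E\langle\xi_y,\xi_z\rangle$. Applying Theorem \ref{known}(B) in $L_x$ and averaging over $x$ gives
$$\bigl|\langle A\xi,\xi\rangle-\|A\xi\|^2\bigr|\le\lambda\bigl(\|\xi\|^2-\|A\xi\|^2\bigr).$$
So every $t$ in the spectrum satisfies $|t-t^2|\le\lambda(1-t^2)$, and hence $t=1$ or $|t|\le2\lambda$. If $A\xi=\xi$, then $\E\|\xi_x-\xi_y\|^2=0$, so $\xi$ is constant.
\end{proof}

Let $c:G\times\Omega\to G'$ be a cocycle. A \emph{section} of $c$ is a measurable map $\varphi:\Omega\times V\to V'$ with
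$$\varphi(g\omega,gx)=c(g,\omega)\varphi(\omega,x).$$
Since $G$ acts freely on $V$, a section can be prescribed arbitrarily on orbit representatives in $V$. All equivariant choices below are made in this way. We suppress $\omega$ and write $\ell(x,y)=d(\varphi(x),\varphi(y))$.

\begin{theorem}\label{short}
There is a constant $C_1=C_1(\epsilon)$ such that a.a.s.\ every cocycle $G\times\Omega\to G'$ over an ergodic p.m.p.\ action has a section with
$$\E\,\ell(x,y)^2\le C_1(\log\log n)^2.$$
\end{theorem}

Put $r=\lceil\sqrt{10C_1}\,\log\log n\rceil$. The next theorem involves only a single vertex and its link.

\begin{theorem}\label{local}
There is $m=n^{o(1)}$ such that a.a.s.\ the following holds. For every $x\in V$ and every map $\varphi$ from $x$ and its neighbours to $V'$, there is a set $\Lambda\subset V'$ with $|\Lambda|\le m$ such that all but a fraction $1/20$ of the oriented edges $(y,z)$ of $L_x$ have this property. If $\varphi(y)$ and $\varphi(z)$ are within distance $r$ of $\varphi(x)$, and $\gamma$ is a geodesic from $\varphi(y)$ to $\varphi(z)$, then either

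(a) $\gamma$ meets $\Lambda$, or

(b) $Y'=Y$ and there is $h\in G$ with $hx\in\Lambda$ and $hy\in\gamma$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal S=V'\sqcup G$ if $Y'=Y$, and $\mathcal S=V'$ otherwise. A pair $(g,\omega)$ permutes $\mathcal S$ by
$$a\mapsto c(g,\omega)a\quad(a\in V'),\qquad h\mapsto c(g,\omega)hg^{-1}\quad(h\in G).$$
Together with the action on $\Omega$, this defines a unitary representation of $G$ on $\mathcal H=L^2(\Omega;\ell^2\mathcal S)$. We claim that $\mathcal H$ has a nonzero invariant vector.

Take the section of Theorem \ref{short}, so that $\P(\ell>r)\le1/10$. Choose equivariantly the sets $\Lambda_x$ of Theorem \ref{local}. For each oriented edge $(y,z)$ with $\ell(y,z)\le2r$, choose equivariantly a geodesic $\gamma_{yz}$ from $\varphi(y)$ to $\varphi(z)$; for the other edges put $\gamma_{yz}=\emptyset$. For $B\subset V'$ and $x\in V$ put
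$$[B]_x=B\cup\{h\in G: hx\in B\}\subset\mathcal S,$$
omitting the second set when $Y'$ is independent of $Y$. Then $|[B]_x|\le2|B|$.

Let $\xi_x\in\mathcal H$ be the indicator of $[\Lambda_x]_x$, and let $\zeta_{yz}\in\mathcal H$ be the indicator of $[\gamma_{yz}]_y$. Both families are equivariant and have norm $n^{o(1)}$. By Theorem \ref{local}, the two sets meet with probability at least $1-2/10-1/20$. Hence
$$\E\langle\xi_x,\zeta_{yz}\rangle\ge1/2.$$
Let $\bar\xi_{yz}$ be the average of $\xi_x$ over the faces $xyz$ containing the edge $yz$. This is the value of $A_y\xi$ at $z$. If $\mathcal H$ has no nonzero invariant vector, then Theorem \ref{known}(B) and Lemma \ref{garland} give
$$\E\|\bar\xi_{yz}\|^2\le\|A\xi\|^2+\lambda^2\|\xi\|^2\le5\lambda^2\|\xi\|^2.$$
Therefore $1/2\le\E\langle\bar\xi_{yz},\zeta_{yz}\rangle\le\lambda n^{o(1)}$, which is false for large $n$. This proves the claim.

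Each of the summands $L^2(\Omega;\ell^2V')$ and $L^2(\Omega;\ell^2G)$ is invariant, so one of them contains a nonzero invariant vector. By ergodicity this vector is nonzero at almost every $\omega$. Let $F(\omega)$ be the finite set on which its absolute value is maximal. By ergodicity $|F(\omega)|$ is constant.

Suppose first that $F(\omega)\subset V'$, so that $F(g\omega)=c(g,\omega)F(\omega)$. The torsion free group $G'$ acts freely on the nonempty finite subsets of $V'$. Fix orbit representatives for this action, and write $F(\omega)=b(\omega)F_0(\omega)$ with $F_0(\omega)$ a representative. Then $b(g\omega)=c(g,\omega)b(\omega)$, and $c$ is cohomologous to the trivial homomorphism.

Suppose next that $Y'=Y$ and $F(\omega)\subset G$, so that $F(g\omega)=c(g,\omega)F(\omega)g^{-1}$. The probability that $h\in F(\omega)^{-1}F(\omega)$ is a summable function of $h$, constant on conjugacy classes. It therefore vanishes for $h\ne1$. So $F(\omega)$ is a single element $b(\omega)$, and $c(g,\omega)=b(g\omega)\,g\,b(\omega)^{-1}$.
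\end{proof}

\section{Local structure of maps of links}

This section proves Theorem \ref{local}. Put $M=\lceil\log n\rceil$, so that $r^2=o(M)$. For $U\subset[n]$ let $f(U)$ be the number of faces of $Y'$ with all vertices in $U$. A.a.s.
\begin{equation}\label{sparse}
|U|\ge(3/5+\epsilon/2)f(U)\qquad\text{whenever }|U|\le M.
\end{equation}
Indeed, given $k\le M$, let $j\ge k$ be the least integer with $(3/5+\epsilon/2)j>k$. The expected number of sets of size $k$ containing $j$ faces is at most $n^kk^{3j}n^{-(3/5+\epsilon)j}\le(M^3n^{-\epsilon/2})^j$, and the sum over $k$ tends to zero.

Define
$$\kappa(U)=|U|-\tfrac35f(U).$$
By (\ref{sparse}), for $|U|\le M$ we have $\kappa(U)\ge\epsilon|U|/2$ and $f(U)\le2M$. Call a face or a triple \emph{crossing} for $U_1,U_2$ if it lies in $U_1\cup U_2$ but in neither set. If there are $j$ crossing faces, then
\begin{equation}\label{sub}
\kappa(U_1)+\kappa(U_2)=\kappa(U_1\cup U_2)+\kappa(U_1\cap U_2)+\tfrac35j.
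\end{equation}

\begin{definition}{\rm
A set $K\subset[n]$ with $|K|\le M$ is \emph{closed} if $\kappa(K')\ge\kappa(K)$ whenever $K\subset K'$ and $|K'|\le M$. For $|W|\le\epsilon M/4$, let $\kappa^*(W)$ be the minimum of $\kappa$ over supersets of $W$ of size at most $M$, and let $\cl(W)$ be the largest set attaining it.}
\end{definition}

Every set attaining the minimum has size at most $2|W|/\epsilon\le M/2$. By (\ref{sub}), the union of two such sets also attains it. So $\cl(W)$ is well defined. The same identity shows that $W\subset W'$ implies $\cl(W)\subset\cl(W')$. Clearly
\begin{equation}\label{mono}
\kappa^*(W)\le\kappa^*(W\cup U)\le\kappa^*(W)+|U|.
\end{equation}

We first show that closed sets are convex. For this we remove small 2-cycles. A \emph{minimal cycle} is a pure 2-complex with $b_2=1$ whose proper subcomplexes have $b_2=0$. Costa and Farber \cite[Corollary 2.6]{CF2} proved that a minimal cycle with $v$ vertices and fewer than $2v$ faces has a face whose boundary is null-homotopic in the complement of that face. By (\ref{sparse}), this applies to every minimal cycle in $Y'$ with at most $M$ vertices. Deleting such faces one at a time, we obtain a subcomplex $Y^\circ\subset Y'$ with no nonzero rational 2-cycle on at most $M$ vertices. It has the same fundamental group as $Y'$, and its universal cover has the same 1-skeleton as $\tilde Y'$.

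Given $K\subset[n]$, call a vertex, edge or face \emph{old} if all its labels lie in $K$, and \emph{new} otherwise.

\begin{lemma}\label{edges}
Let $K$ be nonempty and closed. Let $\F$ be a nonempty set of new faces of $Y^\circ$ which, together with $K$, has at most $M$ vertices. Then the number $e(\F)$ of new edges of these faces satisfies $2e(\F)>3|\F|$.
\end{lemma}

\begin{proof}
We may assume that the complex spanned by $\F$ is connected. Let $v$ be its number of new vertices, $e=e(\F)$ and $f=|\F|$.

Suppose that it has no old vertex. Its Euler characteristic is at most one, so $e\ge f+v-1$. If $2e\le3f$, then $f\ge2v-2$. Since $5v>3f$ by (\ref{sparse}), we get $v\le5$. But a complex with $b_2=0$ has $f\le\binom{v-1}2$, which is less than $2v-2$ for $3\le v\le5$. This is a contradiction.

Suppose now that it has an old vertex. Let $B$ be the complete graph on $K$, and let $Z$ be the union of $B$ and the faces in $\F$. We claim that $H_2(Z,B;\Q)=0$. Otherwise take a relative cycle with minimal support. Let this support have $f_0$ faces, $e_0$ new edges and $v_0$ new vertices. The boundary of the cycle is a 1-cycle in $B$. It is nonzero by the choice of $Y^\circ$, so it has at least three edges. Every new edge of the support lies in at least two of its faces, and hence $3f_0\ge2e_0+3$. By minimality the support is connected and its relative second Betti number is one. It meets $B$, so $v_0-e_0+f_0\le1$. Thus $v_0\le(f_0-1)/2$, whereas closedness gives $v_0\ge\frac35f_0$. This proves the claim.

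The relative Euler characteristic now gives $v-e+f\le0$. Closedness gives $v\ge\frac35f$, so $e\ge\frac85f$.
\end{proof}

\begin{lemma}\label{convex}
Let $K$ be closed with $|K|\le M/2$. Let $\beta$ be a path in $\tilde Y'$ of length at most $2r$ with labels in $K$, and let $\gamma$ be a geodesic with the same endpoints. Let $D$ be a van Kampen diagram of minimal area over $Y^\circ$ for the loop $\beta\gamma^{-1}$. Then $D$ has $O(r)$ vertices, and all of them are old.
\end{lemma}

\begin{proof}
The bound on the size follows from Theorem \ref{known}(A). In particular, Lemma \ref{edges} applies to sets of new faces occurring in $D$. We sort these faces by multiplicity, as in \cite{Ol}. Let $\F_j$ be the set of new faces of $Y^\circ$ occurring at least $j$ times in $D$. Let $s$ be the total number of old sides of new faces of $D$.

Consider a new edge of $Y^\circ$, and let the faces containing it occur $m_1\ge m_2\ge\cdots$ times in $D$. By minimality, no two copies of one face are adjacent in $D$. So $\partial D$ passes over this edge at least $2m_1-\sum_im_i$ times. Since $\beta$ has no new edges, summation shows that the number of new edges of $\gamma$ is at least
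$$2\sum_je(\F_j)-\Bigl(3\sum_j|\F_j|-s\Bigr).$$
If $D$ has a new face, this exceeds $s$ by Lemma \ref{edges}. If $D$ has a new vertex but no new face, then $s=0$ and the vertex lies on $\gamma$. So whenever $D$ has a new vertex, $\gamma$ has more than $s$ new edges.

In that case consider, in $D$ and modulo 2, the chain
$$\gamma+\partial(\text{sum of the new faces})=\beta+\partial(\text{sum of the old faces}).$$
The right side shows that it consists of old edges. The left side then shows that it has fewer edges than $\gamma$. It contains a path joining the endpoints of $\gamma$. The lift of this path to $\tilde Y'$ is shorter than $\gamma$, a contradiction.
\end{proof}

The next lemma compares the edges of a link with arbitrary pairs of vertices. A \emph{frame} consists of a label $u$, a set $C\ni u$, and sets $K_v\supset C\cup\{v\}$ of size at most $M/2$, one for each $v\ne u$. Given a frame and two distinct labels $v,w\ne u$, put $K=K_v\cup K_w$. A \emph{witness} for $\{v,w\}$ is a set of at most $2M$ triples of one of the following kinds:
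\begin{enumerate}
\item the empty set, provided that $K_v\cap K_w\ne C$;
\item a single triple which is crossing for $K_v,K_w$ and which, in the case $Y'=Y$, is different from $uvw$;
\item a set $\F$ of triples not contained in $K$, such that the union $K'$ of $K$ and these triples satisfies $|K'|\le M$ and $|K'\setminus K|<\frac35|\F|$.
\end{enumerate}
The witnesses depend only on the frame. In the case $Y'=Y$, no witness for $\{v,w\}$ contains the triple $uvw$. The pair $\{v,w\}$ is \emph{bad} for a complex if some witness consists of faces of that complex. Thus a pair is not bad for $Y'$ exactly when
\begin{equation}\label{good}
\begin{gathered}
K_v\cap K_w=C,\quad K\text{ is closed, and }Y'\text{ has no crossing face}\\
\text{for }K_v,K_w\text{ except possibly }uvw\text{ when }Y'=Y.
\end{gathered}
\end{equation}

\begin{lemma}\label{frames}
Let $\theta=10^{-3}$. A.a.s., for every frame with at most $\theta n^2$ pairs bad for $Y'$, fewer than $16\theta pn^2$ of these pairs are edges of the link of $u$ in $Y$.
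\end{lemma}

\begin{proof}
Put $q=1/(4M)$. Form a set $S$ by selecting each face of $Y$ independently with probability $q$. Let $Y'_0=Y\setminus S$ if $Y'=Y$, and let $Y_0'=Y'$ otherwise. Given $Y'_0$, the triples belong to $S$ independently, each with probability at most $2pq$.

Let $\mathcal E$ be the event that some frame has at most $\theta n^2$ pairs bad for $Y'_0$, and that at least $4\theta pqn^2$ of them satisfy $uvw\in S$. Condition on $Y_0'$. For a given frame, Chernoff's bound gives probability at most $\exp(-\frac23\theta pqn^2)$. There are $\exp(O(n\log^2n))$ frames, and $pqn^2\ge n^{1+\epsilon}/(4M)$. Hence $\mathcal E$ has probability at most $e^{-n}$.

Now fix $Y,Y'$ violating the lemma, and a frame with $N\ge16\theta pn^2$ bad link edges and at most $\theta n^2$ bad pairs. Choose a witness in $Y'$ for each of these edges. The probability that $uvw\in S$ while the witness of $\{v,w\}$ remains in $Y'_0$ is at least $q(1-2Mq)=q/2$. The number of edges for which this happens is at most $N$ and has mean at least $Nq/2$. So it is at least $Nq/4$ with probability at least $q/4$. In that case $\mathcal E$ occurs, since pairs bad for $Y'_0$ are bad for $Y'$. The probability of violating the lemma is therefore at most $4e^{-n}/q$.
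\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $u$ be the label of $x$. The neighbours $y$ of $x$ correspond to the labels $v\ne u$. If $d(\varphi(x),\varphi(y))\le r$, choose a geodesic $\gamma_v$ from $\varphi(x)$ to $\varphi(y)$, and let $U_v$ consist of $v$ and the labels on $\gamma_v$. Otherwise put $U_v=\{v\}$. Thus $|U_v|\le r+2$.

We construct a frame by sampling. Let $v_1,v_2,\dots$ be independent uniform labels different from $u$. Let $W_t$ consist of $u$, the label of $\varphi(x)$, and $U_{v_1}\cup\dots\cup U_{v_t}$. Put $T=2500(r+2)$. For $t\le T+1$ these sets and their closures have size $O(r^2)$. Let $a_t$ be the mean of $\kappa^*(W_t)$. For $W=W_t$ with $t<T$, put
$$I(v,w)=\kappa^*(W\cup U_v)+\kappa^*(W\cup U_w)-\kappa^*(W\cup U_v\cup U_w)-\kappa^*(W),$$
and put $C=\cl(W)$, $K_v=\cl(W\cup U_v)$. By (\ref{sub}),
$$I(v,w)=\bigl[\kappa(K_v\cup K_w)-\kappa^*(W\cup U_v\cup U_w)\bigr]+\bigl[\kappa(K_v\cap K_w)-\kappa(C)\bigr]+\tfrac35j,$$
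where $j$ is the number of crossing faces. All three terms are nonnegative. If $I(v,w)=0$, they all vanish and (\ref{good}) holds; here we use that $C$ is the largest minimizer. Otherwise $I(v,w)\ge1/5$.

The mean of $I(v,w)$ over $W_t$ and independent uniform $v,w$ is $2a_{t+1}-a_t-a_{t+2}$. The sum of these means over $0\le t<T$ is $(a_1-a_0)-(a_{T+1}-a_T)$, which is at most $r+2$ by (\ref{mono}). So for some $t$ and some value of $W_t$, at most $n^2/500$ ordered pairs have $I(v,w)>0$. Fix this frame. It has at most $\theta n^2$ bad pairs. By Lemma \ref{frames}, the fraction of bad edges in $L_x$ is at most $16\theta/0.4<1/20$.

Let $r'=O(r)$ be the bound on the number of vertices in Lemma \ref{convex}. Let $\Lambda$ be the set of endpoints of paths from $\varphi(x)$ that have length at most $r'$ and labels in $C$. A path is determined by its initial point and its labels, so
$$|\Lambda|\le(M+1)^{r'}=\exp\bigl(O((\log\log n)^2)\bigr)=n^{o(1)}.$$

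Consider an edge $(y,z)$ of $L_x$ whose labels $v,w$ satisfy (\ref{good}), and a geodesic $\gamma$ as in the theorem. Apply Lemma \ref{convex} to $K=K_v\cup K_w$ and $\beta=\gamma_v^{-1}\gamma_w$. All labels of the diagram $D$ lie in $K$. Colour its vertices white, red or blue according as their labels lie in $C$, $K_v\setminus C$ or $K_w\setminus C$. There is no blue vertex on $\gamma_v$ and no red vertex on $\gamma_w$. Their common initial vertex is white. Let $Q$ be its component in the white subgraph of $D$. Under the lift of $D$ to $\tilde Y'$, the set $Q$ maps into $\Lambda$. If $Q$ meets $\gamma$, then (a) holds.

Suppose that $Q$ misses $\gamma$. Call an edge of $D$ \emph{marked} if it joins $Q$ to a red vertex. Every neighbour of $Q$ outside $Q$ is red or blue. The path $\gamma_v$ starts in $Q$ and ends outside $Q$, so it traverses marked edges an odd number of times. The paths $\gamma_w$ and $\gamma$ traverse none. Hence some face of $D$ has an odd number of marked sides. Such a face has one vertex in $Q$, one red vertex and one blue vertex. It is a crossing face, so by (\ref{good}) we have $Y'=Y$, and its labels are $u,v,w$ in this order.

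The red--blue side of this face is not interior to $D$. Indeed, the face on its other side would also be crossing, and would be a second copy of $uvw$, contrary to minimality. So this side lies on $\partial D$, and therefore on $\gamma$. The lift of the face is the image of $xyz$ under some $h\in G$. Then $hx\in\Lambda$ and $hy\in\gamma$, which is (b).
\end{proof}

\section{Proof of Theorem \ref{short}}\label{prfshort}

We first find a section of finite energy. This step uses nothing about $V'$ except the triangle inequality.

\begin{lemma}\label{integrable}
Every cocycle over an ergodic p.m.p.\ action of $G$ has a section with $\E\,\ell(x,y)^2<\infty$.
\end{lemma}

\begin{proof}
Put $k=\lceil9/\epsilon\rceil$. In any link, the stationary probabilities are at least $n^{-2}$, and $\lambda^k\le n^{-3}$. So the $k$-step walk from any vertex reaches $y$ with probability at least $\pi_x(y)/2$.

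Suppose that a section satisfies $\P(\ell>L)\le\theta$, where $0<\theta\le\lambda$. We shall change it on a set of probability at most $4\theta$ and obtain a section with
\begin{equation}\label{step}
\P(\ell>2kL)\le\theta/(8k^2).
\end{equation}
Let $B_x$ be the set of neighbours $y$ of $x$ with $\ell(x,y)>L$. Call $x$ \emph{heavy} if $\pi_x(B_x)>1/4$, and \emph{light} otherwise. The probability that $x$ is heavy is at most $4\theta$. Apply Lemma \ref{garland} to the representation $L^2(\Omega)$ and the indicator of heaviness. By ergodicity the invariant vectors are the constants, so
\begin{equation}\label{heavy}
\P(x,y\text{ both heavy})\le(4\theta)^2+2\lambda\cdot4\theta\le24\lambda\theta.
\end{equation}

If $x$ is light, Chebyshev's inequality in $L_x$ gives
$$\pi_x\{A_x1_{B_x}\ge1/2\}\le16\lambda^2\pi_x(B_x).$$
The value of $A_x1_{B_x}$ at $y$ is the fraction of the faces $xyz$ with $\ell(x,z)>L$. If this fraction and the corresponding one for $y$ are both less than $1/2$, then some $z$ has $\ell(x,z),\ell(y,z)\le L$. Therefore
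\begin{equation}\label{light}
\P(x,y\text{ both light},\ \ell(x,y)>2L)\le32\lambda^2\theta\le\lambda\theta.
\end{equation}

Call an edge \emph{good} if its ends are light and $\ell\le2L$ on it. Let $\beta_x$ be the fraction of edges of $L_x$ that are not good. By (\ref{heavy}) and (\ref{light}),
$$\E[1_{x\text{ heavy}}\,\beta_x]\le49\lambda\theta.$$
A stationary walk of $k$ steps in $L_x$ uses only good edges except with probability at most $k\beta_x$. Hence two independent vertices of $L_x$, distributed according to $\pi_x$, are joined by $k$ good edges except with probability at most $2k\beta_x$. So there is a neighbour $y'$ of $x$ with
$$\pi_x\{y: d(\varphi(y'),\varphi(y))>2kL\}\le2k\beta_x.$$
For every heavy $x$, choose the neighbour $y'$ with this property and the least label, and replace $\varphi(x)$ by $\varphi(y')$. Keep the values at light vertices. Considering edges with zero, two and one heavy ends, we get for the new section
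$$\P(\ell>2kL)\le\lambda\theta+24\lambda\theta+4k\cdot49\lambda\theta.$$
This implies (\ref{step}) for large $n$.

Now start with any section, and choose $L_0$ with $\P(\ell>L_0)\le\lambda$. Iterate the construction with $L_j=(2k)^jL_0$ and $\theta_j=\lambda(8k^2)^{-j}$. By the Borel--Cantelli lemma, almost every value changes only finitely often. The limit is a section satisfying
$$\P(\ell>L_j)\le\theta_j+8\sum_{i\ge j}\theta_i=O(\theta_j).$$
Since $\sum_jL_{j+1}^2\theta_j<\infty$, its energy is finite.
\end{proof}

Next we prove a Poincar\'e inequality for maps from a link to $V'$. Put
$$\eta=10^{-4},\qquad R=\Bigl\lceil\frac{\log n}{\log(1+\eta)}\Bigr\rceil,\qquad s=100\delta,\qquad t=s+\delta\lceil\log_2R\rceil.$$
Thus $t=O(\log\log n)$.

\begin{lemma}\label{poincare}
Let $\varphi$ map the vertices of $L_x$ to $V'$. Let $o\in V'$ minimize $S=\sum_y\pi_x(y)\,d(o,\varphi(y))^2$. Then the mean of $d(\varphi(y),\varphi(z))^2$ over the edges of $L_x$ is at least $\frac32S-100t^2$.
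\end{lemma}

\begin{proof}
In this proof, $\E$ is the mean over the oriented edges $(y,z)$ of $L_x$. Put $\varrho(y)=d(o,\varphi(y))$. For a set $U$ of vertices let $a_U=\sum_{y\in U}\pi_x(y)\varrho(y)$. Let $a\le\sqrt S$ be the same sum over all vertices. Let $H$ be the subgraph formed by the edges with $(\varphi(y)|\varphi(z))_o\ge t$.

We decompose $H$ by region growing, as in \cite{LR}. Give $y$ the weight $\pi_x(y)\varrho(y)^2$. Choose a remaining vertex of maximal weight. Grow a ball around it in the remaining part of $H$, until the next sphere has at most $\eta$ times the weight of the ball. This happens at radius at most $R$, because the remaining weight is at most $n$ times the weight of the centre. Remove the ball and the sphere, and repeat while positive weight remains. The removed spheres have total weight at most $\eta S$. Every edge of $H$ lies in one ball or has an end in a sphere.

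Let $U$ be a ball with centre $y_0$ and at least two vertices. Then $\varrho(y_0)\ge t$, and (\ref{chain}) gives $(\varphi(y_0)|\varphi(y))_o\ge s$ for all $y\in U$. Let $o'$ be the vertex at distance $s$ from $o$ on a geodesic to $\varphi(y_0)$. For $y\in U$ we have $(o'|\varphi(y))_o\ge s-\delta$, that is, $d(o',\varphi(y))\le\varrho(y)-(s-2\delta)$. For the other vertices, $d(o',\varphi(y))\le\varrho(y)+s$. The minimality of $o$ gives
$$0\le-2(s-2\delta)a_U+2s(a-a_U)+s^2,$$
and hence $a_U\le0.51a+s/3$.

Apply Theorem \ref{known}(B) to each of the functions $\varrho1_U$, and apply the Cauchy--Schwarz inequality to the edges meeting a sphere. We obtain
$$\E[\varrho(y)\varrho(z)1_H]\le\sum_Ua_U^2+\lambda S+2\sqrt\eta\,S\le0.51a^2+\frac{sa}3+(\lambda+0.02)S,$$
where the sum is over the balls with at least two vertices. Theorem \ref{known}(B) also gives $\E[\varrho(y)\varrho(z)]\ge a^2-\lambda S$.

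On edges of $H$ we use $d(\varphi(y),\varphi(z))\ge|\varrho(y)-\varrho(z)|$. On the other edges we use $d(\varphi(y),\varphi(z))=\varrho(y)+\varrho(z)-2(\varphi(y)|\varphi(z))_o$. In both cases
$$d(\varphi(y),\varphi(z))^2\ge(\varrho(y)+\varrho(z))^2-4\varrho(y)\varrho(z)1_H-4t(\varrho(y)+\varrho(z)).$$
Averaging and using $a^2\le S$, we find that the mean of the left side is at least
$$(1.88-6\lambda)S-10t\sqrt S\ \ge\ \tfrac32S-100t^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
By Lemma \ref{integrable}, the infimum of the energy $E=\E\,\ell(x,y)^2$ over all sections is finite. Choose a section whose energy is within $1/n$ of the infimum. For each $x$ choose equivariantly a point $o(x)$ as in Lemma \ref{poincare}, and let $S_x$ be the corresponding minimum.

Fix a label $u$, and replace $\varphi(x)$ by $o(x)$ at all vertices with this label. No two of them are adjacent, so the energy decreases by
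$$2\,\E\bigl[1_{x\text{ has label }u}\,\bigl(\ell(x,y)^2-S_x\bigr)\bigr].$$
This is at most $1/n$. Summing over $u$ gives $E\le\E S_x+1/2$. By Lemma \ref{poincare} and the symmetry of the random face,
$$\tfrac32\,\E S_x\le\E\,\ell(y,z)^2+100t^2=E+100t^2.$$
Hence $E\le203t^2=O((\log\log n)^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{last}

(A) Let $H\le G$ have finite index and let $\tau:H\to G$ be a homomorphism. Choose coset representatives $s:G/H\to G$ with $s(H)=1$. Then $c(g,\omega)=\tau(s(g\omega)^{-1}gs(\omega))$ is a cocycle over the ergodic action on $G/H$, and $c(h,H)=\tau(h)$ for $h\in H$. By Theorem \ref{thm1}(A), $\tau$ is trivial or conjugate to the inclusion.

\medskip
(D) The statement on homomorphisms is Theorem \ref{thm1}(B) for a one-point space. For the other statement, let $\Sigma$ be a coupling of $G$ and $G'$, and let $\Omega$ be a fundamental domain of $G'$. For $g\in G$ and $\omega\in\Omega$, let $c(g,\omega)\in G'$ be the element with $(g,c(g,\omega))\omega\in\Omega$. This defines an action of $G$ on $\Omega$, preserving a finite measure, and a cocycle over it. If $c$ is cohomologous to $\tau$ by means of $b$, then
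\begin{equation}\label{domain}
\Omega_b=\{(1,b(\omega)^{-1})\omega:\omega\in\Omega\}
\end{equation}
is a fundamental domain of $G'$ invariant under all the pairs $(g,\tau(g))$. An infinite group acting with a fundamental domain preserves no set of finite positive measure. So $\tau$ cannot be trivial. Almost every ergodic component of a coupling is again a coupling \cite{Fu}, so we may assume that the action on $\Omega$ is ergodic. Theorem \ref{thm1}(B) now gives a contradiction.

\medskip
(B) Consider first a coupling of $G$ with itself. By the preceding paragraph and Theorem \ref{thm1}(A), its cocycle is cohomologous to the identity on almost every ergodic component. It is therefore cohomologous to the identity on the whole space \cite{FMW}. Send $(1,h)\Omega_b$ to $h^{-1}$, with $\Omega_b$ as in (\ref{domain}). This defines a map $\Psi$ from the coupling to $G$ such that
$$\Psi((g_1,g_2)\sigma)=g_1\Psi(\sigma)g_2^{-1}.$$

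The rest is Furman's argument \cite{Fu}, see also \cite{Ki}, \cite{BFS}. Let $\Sigma$ be a coupling of $G$ and $\Gamma$, with fundamental domains of measures $m_G$ and $m_\Gamma$. The quotient of $\Sigma\times\Sigma$ by the diagonal action of $\Gamma$ is a coupling of $G$ with itself. So there is a $\Gamma$-invariant map $\Psi:\Sigma\times\Sigma\to G$ with $\Psi(g_1\sigma_1,g_2\sigma_2)=g_1\Psi(\sigma_1,\sigma_2)g_2^{-1}$. The function
$$\Psi(\sigma_1,\sigma_2)\,\Psi(\sigma_2,\sigma_3)\,\Psi(\sigma_1,\sigma_3)^{-1}$$
is invariant under $\Gamma$ and under the actions of $G$ on the last two coordinates. It descends to the quotient of $\Sigma^3$ by these actions, which has finite measure. The action of $G$ on the first coordinate preserves this measure and conjugates the function. Its distribution is thus a finite conjugation invariant measure on $G$, and is concentrated at $1$.

By Fubini's theorem we can fix $\sigma_3$ so that $\Phi=\Psi(\cdot,\sigma_3)$ is $G$-equivariant and $\Psi(\sigma_1,\sigma_2)=\Phi(\sigma_1)\Phi(\sigma_2)^{-1}$. The $\Gamma$-invariance of $\Psi$ shows that $\Phi(\sigma)^{-1}\Phi(\gamma\sigma)$ does not depend on $\sigma$, for each $\gamma\in\Gamma$. Hence there is a homomorphism $\rho:\Gamma\to G$ with
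\begin{equation}\label{Phi}
\Phi(g\gamma\sigma)=g\,\Phi(\sigma)\,\rho(\gamma)^{-1}.
\end{equation}
Each fibre of $\Phi$ is a fundamental domain of $G$ and is invariant under $\ker\rho$. So $\ker\rho$ is finite. The preimage of each coset $g\rho(\Gamma)$ is $\Gamma$-invariant, with a fundamental domain of measure $m_G/|\ker\rho|$. Therefore
\begin{equation}\label{index}
m_\Gamma=m_G\,\frac{[G:\rho(\Gamma)]}{|\ker\rho|},
\end{equation}
and the index is finite.

\medskip
(C) Popa and Vaes \cite{PV} proved that, for a free ergodic p.m.p.\ action of a non-elementary hyperbolic group, $L^\infty(\Omega)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy. So an isomorphism of the crossed products implies orbit equivalence.

An orbit equivalence gives a coupling $\Sigma$ with $m_G=m_\Gamma$, in which $\Sigma/\Gamma$ and $\Sigma/G$ are the given actions of $G$ and $\Gamma$. By (\ref{Phi}), the action of $G$ on $\Omega$ factors onto the finite set $G/\rho(\Gamma)$. It is weakly mixing, so $\rho$ is onto. By (\ref{index}), $\rho$ is injective. The set $\Phi^{-1}(1)$ is then a fundamental domain of both groups and is invariant under the pairs $(\rho(\gamma),\gamma)$. Both given actions are identified with the action of these pairs on it, so they are conjugate. \qed

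\end{document}
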